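\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Imp}{\operatorname{Imp}}
\newcommand{\sect}[1]{\bigskip\noindent{\bf #1}}

\begin{document}
\title[Cremer points are accessible]{Biaccessibility in Quadratic Julia Sets:\\ Cremer Points Are Accessible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a quadratic polynomial with a Cremer fixed point $\alpha$. By work of Schleicher and Zakeri, only $\alpha$ and its iterated preimages can be biaccessible in the Julia set of $f$. We prove the converse, with no condition on the rotation number:
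\begin{enumerate}
\item[$\bullet$] Uncountably many external rays land at $\alpha$, and have the single point $\alpha$ as their impression.
\item[$\bullet$] A point of the Julia set is biaccessible if and only if its orbit contains $\alpha$.
\end{enumerate}
This answers questions of Milnor and McMullen. As a corollary, every Cremer periodic point of a quadratic polynomial is accessible. The proof uses the a priori bounds of Dudko--Lyubich and Dudko--Lim.
\end{abstract}

\maketitle

\noindent{\bf \S 1. Introduction.}
A fixed point of a polynomial with multiplier $\lambda=e^{2\pi i\theta}$, $\theta$ irrational, is of {\it Siegel} type if the map is conjugate to a rotation near it, and of {\it Cremer} type otherwise. A quadratic polynomial with such a fixed point is affinely conjugate to
$$f=f_\theta:z\mapsto\lambda z+z^2,\qquad 0<\theta<1 .$$
The fixed points of $f$ are $\alpha=0$ and the repelling point $\beta=1-\lambda$. The critical point is $c_0=-\lambda/2$, and the involution $\tau(z)=-\lambda-z$ exchanges the two preimages of any point. The filled Julia set $K(f)$ is a full continuum in the disk $|z|\le2$. In the Cremer case it has no interior and equals the Julia set $J(f)$.

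Milnor asked in 1992 whether an external ray can land at a Cremer point \cite[Problem 4]{Milnor}. McMullen asked whether the Julia set of a Cremer quadratic can contain a point where two rays land (see \cite{SZ}). The main theorem of \cite{Zakeri} reduces the second question to the first, and leaves open the possibility that such points never exist. The problem is recorded as open in \cite{BBCO}, and we know of no rotation number for which it has been decided since. It cannot be settled by a local argument, because Biswas has constructed germs whose Cremer point is inaccessible even from the complement of a hedgehog \cite{Biswas}.

We show that both answers are positive for {\it every} Cremer quadratic (Theorem \ref{main} in {\bf \S 8}). We approximate $f$ by Siegel polynomials of bounded type. In {\bf \S 5} and {\bf \S 6} we map their Siegel disks onto an explicit model with uniformly bounded dilatation. The model shows that certain boundary arcs, of a fixed combinatorial size, lie close to $\alpha$. In {\bf \S 7} we construct small barriers over these arcs. The barriers trap a fixed set of ray tails, and this property survives in the limit.

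\sect{\S 2. Accessibility and rotation sets.}
Let $\varphi$ be the B\"ottcher map of $f$. The {\it external ray} of angle $t\in\R/\Z$ is the curve $R_t(s)=\varphi^{-1}(e^{s+2\pi it})$, where $s>0$ is the {\it potential}. The point $R_t(s)$ depends continuously on $(\theta,t,s)$. A point of $J(f)$ is {\it accessible} if some ray lands there as $s\to0$, and {\it biaccessible} if at least two do. The {\it impression} $\Imp(t)$ is the set of limit points of $R_{t'}(s)$ as $(t',s)\to(t,0)$. It is upper semicontinuous in $t$, and $f(\Imp(t))=\Imp(2t)$. If $\Imp(t)$ is a single point, then $R_t$ lands at it.

We recall some standard facts from \cite{BS,Zbook}. There is a unique minimal Cantor set $\Lambda=\Lambda_\theta\subset\R/\Z$ on which doubling respects the cyclic order and has rotation number $\theta$. There is a monotone continuous map $\Pi:\R/\Z\to\R/\Z$ of degree one with $\Pi(2t)=\Pi(t)+\theta$ on $\Lambda$. The gaps of $\Lambda$ are the arcs
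$$W_k=\operatorname{int}\Pi^{-1}(-k\theta),\qquad k\ge0,$$
and $W_k$ has length $2^{-k-1}$. Doubling maps $W_{k+1}$ homeomorphically onto $W_k$, and $0\in W_0$. The set $\Lambda$ carries a unique invariant probability measure $\nu$. It is ergodic and has full support in $\Lambda$, and $\Pi_*\nu$ is Lebesgue measure.

Let $t_k$ be the angle in $W_k$ with $2^kt_k=0$. Its binary digits are determined by the cyclic order of $0,-\theta,\dots,-k\theta$. So for fixed $k$, the angle $t_k$ does not change when $\theta$ is slightly perturbed.

\sect{\S 3. Arithmetical conditions.}
Write $\theta=[0;a_1,a_2,\dots]$, with convergents $p_n/q_n$, and put $\ell_n=|q_n\theta-p_n|$. We denote by $\|x\|$ the distance from $x$ to $\Z$. We will use
$$\frac1{2q_{n+1}}<\ell_n<\frac1{q_{n+1}},\qquad \ell_{n+2}<\frac{\ell_n}2,\qquad q_{n+1}\ell_n+q_n\ell_{n+1}=1,\qquad \sum_{m\ge n}\frac1{q_m}\le\frac4{q_n}.$$
Any $q_n$ consecutive points of an orbit of $x\mapsto x+\theta$ cut the circle into arcs whose lengths lie in $[\ell_{n-1},2\ell_{n-1})$.

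The number $\theta$ is of {\it bounded type} if $\sup a_n<\infty$. If $f_\theta$ is Cremer, then $\sum q_n^{-1}\log q_{n+1}=\infty$ by Brjuno's theorem \cite{Brjuno}. Since $q_{n+1}\le2a_{n+1}q_n$ and $\sum q_n^{-1}\log q_n<\infty$, this gives
\begin{equation}\label{div}
\sum_{a_{n+1}\ge8}\frac{\log a_{n+1}}{q_n}=\infty .
\end{equation}

For any irrational $\theta$, we fix an integer $n_0$ with $q_{n_0}\|\theta\|>20$ and define
\begin{equation}\label{defb}
b(x)=\sum\frac{\log a_{n+1}}{q_n},\qquad\text{summed over } n\ge n_0\text{ with } a_{n+1}\ge8\text{ and }\|q_nx-\tfrac12\|<\tfrac18 .
\end{equation}

\sect{\S 4. Basic results.}
Our starting point is the following theorem of Zakeri \cite{Zakeri}, whose Cremer part is also proved in \cite{SZ}.

\begin{thm}\label{old}
The orbit of a biaccessible point of $J(f_\theta)$ contains $c_0$ in the Siegel case, and contains $\alpha$ in the Cremer case.
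\end{thm}

The other results on Cremer rays that we know of go in different directions. The critical point is not accessible \cite{Kiwi}. A ray may accumulate on both $\alpha$ and $\tau(\alpha)$ \cite{Sorensen}. For some $\theta$, Lebesgue almost every ray has a one-point impression, but these points are different from $\alpha$ \cite{BBCO}.

More is known about the postcritical set. Cheraghi proved that it is a Cantor bouquet when $\theta$ is non-Brjuno of high type \cite{Ch2}. For general $\theta$, a star-like structure is stated in \cite{DLy} and the Cantor bouquet structure is announced in \cite{Lim}. These statements do not control external rays, and we will not use them.

Suppose now that $\theta$ is of bounded type. Then the Siegel disk $S$ is a quasidisk with $c_0\in\partial S$ \cite{Douady}. Let $z(x)\in\partial S$ be the point of internal angle $x$, normalized by $z(0)=c_0$. Thus $f(z(x))=z(x+\theta)$. Put $c_j=z(j\theta)$ for $j\in\Z$, and $U=\C\setminus\overline S$.

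The {\it bubbles} of $f$ are $B_0=\tau(\overline S)$ and the components of its iterated preimages. Those which meet $\overline S$ form a sequence $B_k$, $k\ge0$, with $f^{\circ k}(B_k)=B_0$ and $B_k\cap\overline S=\{c_{-k}\}$.

\begin{thm}\label{input}
There is a universal constant $C_0$ such that the following hold for every $\theta$ of bounded type.
\begin{enumerate}
\item[(a)] The rays whose angles are the endpoints of $W_k$ land at $c_{-k}$. The open sector which they bound on the side of $W_k$ contains $B_k\setminus\{c_{-k}\}$ \cite{Petersen,Zbook}.
\item[(b)] For all $x$ and $n$, the family of curves in $\widehat\C\setminus\overline S$ joining $z([x,x+\ell_n])$ to $\partial S\setminus z([x-\ell_n,x+2\ell_n])$ has extremal width at most $C_0$ \cite[Theorem 1.1]{DLy}.
\item[(c)] If $q_n\le k<q_{n+1}$, then $\operatorname{diam}B_k\le C_0|c_{-k}-c_{q_n-k}|$. A bubble disjoint from $\overline S$ has diameter at most $C_0$ in the hyperbolic metric of $U$ \cite[Theorem A]{DLim}.
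\end{enumerate}
\end{thm}

Parts (b) and (c), due to Dudko--Lyubich and Dudko--Lim, are the deep inputs of this paper. We quote them from the arXiv preprints. We also need a lemma of Yoccoz, proved in \cite{dFdM}.

\begin{lem}\label{yoccoz}
Let $\Delta_1,\dots,\Delta_{m+1}$ be consecutive intervals, and put $\Delta=\Delta_1\cup\dots\cup\Delta_m$. Suppose that a $C^3$ diffeomorphism of $\Delta$ with negative Schwarzian derivative maps each $\Delta_j$ onto $\Delta_{j+1}$, and that $|\Delta_1|,|\Delta_m|\ge\sigma|\Delta|$. Then $|\Delta_j|$ is comparable to $|\Delta|/\min(j,m+1-j)^2$, with constants depending only on $\sigma$.
\end{lem}

\sect{\S 5. The external circle map.}
In this section and the next, $\theta$ is of bounded type, and the constants in $\lesssim$ and $\asymp$ are universal.

Following P\'erez-Marco \cite{PM}, we uniformize the exterior of the invariant set. The resulting circle map is known to satisfy real a priori bounds (see \cite{DLim}). We derive the form we need from Theorem \ref{input}(b), by adapting the arguments of \'Swi\c atek and Herman for critical circle maps.

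Let $\HH$ be the {\it lower} half-plane, and let $\Psi:\C\setminus\overline\D\to U$ be the Riemann map with $\Psi(1)=c_0$. Put $\chi(w)=\Psi(e^{2\pi iw})$ for $w\in\overline\HH$. Define increasing homeomorphisms $h$ and $F$ of $\R$ by
$$\chi(h(x))=z(x),\qquad h(0)=0,\qquad F(h(x))=h(x+\theta),$$
and set $v=h(\theta)\in(0,1)$.

The map $f:U\setminus B_0\to U$ is a double covering. So its inverse lifts to a conformal isomorphism $G:\HH\to\chi^{-1}(U\setminus B_0)$ with
$$f\circ\chi\circ G=\chi,\qquad G(w+2)=G(w)+1 .$$
This map extends continuously to $\R$, where $\chi\circ G$ runs alternately around $\partial S$ and $\partial B_0$. We choose the lift so that $G=F^{-1}$ on $[v,v+1]$. Then $G([v-1,v])$ is the boundary of the lift $A$ of $B_0$ which touches $\R$ at $0$.

The function $P(w)=G(w)-w/2$ is $2$-periodic and has a limit as $\im w\to-\infty$. By the maximum principle, $\im P\le0$.

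For an open interval $I$, write $\C_I=(\C\setminus\R)\cup I$. By reflection, $G$ extends to a univalent map of $\C_{(v,v+1)}$ which preserves both half-planes. We call the integers the {\it singular points} of $F$, and their preimages under $F^{\circ i}$, $0\le i<j$, those of $F^{\circ j}$. If $F^{\circ j}$ has no singular point in $I$, then its inverse extends univalently to $\C_{F^{\circ j}(I)}$, as a composition of translates of $G$.

The Nevanlinna representation of $G$ has linear coefficient $1/2$ and a nonzero measure $m$ which does not charge $(v,v+1)$. For $u$ in this interval put $m_j=\int(t-u)^{-j}dm(t)$. Then $G'(u)=\frac12+m_2$, and the Schwarzian derivative of $G$ at $u$ is
$$6\,\frac{(\frac12+m_2)m_4-m_3^2}{G'(u)^2}>0 .$$
So away from its singular points, $F$ has negative Schwarzian derivative and $F'\le2$.

Put $d_n(x)=h(x+\ell_n)-h(x)$.

\begin{lem}\label{adjacent}
For $n\ge n_0-1$, we have $d_n(x)\asymp d_n(y)$ whenever $|x-y|\le\ell_n$. Moreover, $d_{n+2}\le(1-c)d_n$ for a universal $c>0$.
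\end{lem}

\begin{proof}
Let $I=[x,x+\ell_n]$, and let $I'$ be an adjacent interval of the same length. Since $2\ell_n<\|\theta\|$, the interval $I-\theta$ is disjoint modulo $1$ from $[x-\ell_n,x+2\ell_n]$. Since $F'\le2$, we have $|h(I-\theta)|\ge|h(I)|/2$.

Consider the semicircles in $\HH$ centered at the common endpoint of $h(I)$ and $h(I')$, with radii between $|h(I')|$ and $|h(I)|/2$. By the previous paragraph, they project into the family of Theorem \ref{input}(b). Hence $|h(I)|\le2e^{\pi C_0}|h(I')|$. This proves the first claim, since of two overlapping intervals of length $\ell_n$, each is covered by the other and one of its neighbors. The second claim follows from the first, because $2\ell_{n+2}<\ell_n$.
\end{proof}

\begin{lem}\label{tips}
For $n\ge n_0$ and $1\le j\le q_n$, we have $d_n(j\theta)\asymp d_{n-1}(j\theta)$.
\end{lem}

\begin{proof}
Write $\ell=\ell_{n-1}$ and $d=d_{n-1}$. We first claim that there is a universal $c\in(0,1/4)$ such that
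\begin{equation}\label{koebe}
(F^{\circ(j-1)})'\asymp\frac{d(j\theta)}{d(\theta)}\quad\text{on }[v-c\,d(\theta),\,v+c\,d(\theta)],\qquad1\le j\le q_n .
\end{equation}
Indeed, $\|i\theta\|\ge\ell$ for $1\le i<q_n$, and $\|i\theta\|<2\ell$ for at most four of these $i$. Split the orbit into these exceptional single steps and the blocks between them.

Consider a step or block starting at $h(x)$. The corresponding iterate has no singular point on at least one of the intervals $h((x-\ell,x+2\ell))$ and $h((x-2\ell,x+\ell))$. By Lemma \ref{adjacent} and Koebe's theorem applied to the inverse, it has bounded distortion on a definite neighborhood of the image under $h$ of the middle third. Composing at most nine such maps gives (\ref{koebe}).

In view of (\ref{koebe}), it remains to prove $d_n(\theta)\gtrsim d(\theta)$. Put
$$s_*=\max\{d_n(\theta),d_n(\theta-\ell_n)\},\qquad s^*=c\,d(\theta),\qquad\kappa=d(q_n\theta)/d(\theta).$$
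We may assume $s^*>4s_*$, and we must bound $L=\log(s^*/s_*)$.

Let $s_*\le s\le s^*$, and write $v+s=h(\theta+x)$, so that $x\ge\ell_n$. By (\ref{koebe}) with $j=q_n$, the interval $h([q_n\theta,q_n\theta+x])$ has length $\asymp\kappa s$. Modulo $1$, the interval $[q_n\theta,q_n\theta+x]$ is $[0,x]$ shifted by $\pm\ell_n$. So Lemma \ref{adjacent} gives $h(x)\asymp\kappa s$. The same argument applies on the left of $v$. Thus
\begin{equation}\label{linear}
|F^{-1}(v\pm s)|\asymp\kappa s,\qquad s_*\le s\le s^* .
\end{equation}

The maps $G_+(w)=G(w)$ and $G_-(w)=G(w-1)$ agree with $F^{-1}$ to the right and to the left of $v$, respectively. Since $G$ is injective, they send the half-disk $\HH\cap\{|w-v|<2s^*\}$ to disjoint sets.

Let $\Gamma_\pm$ be the family of curves in this half-disk joining $v\pm[0,s_*]$ to $v\pm[s^*/2,s^*]$. Each family has extremal length $L/\pi+O(1)$. By the parallel law, $G_+(\Gamma_+)\cup G_-(\Gamma_-)$ has extremal length at most $L/2\pi+O(1)$. On the other hand, by (\ref{linear}), every curve in this union crosses a half-annulus centered at $0$ whose radii have ratio $\asymp e^L$. So the extremal length is at least $L/\pi-O(1)$. Hence $L=O(1)$.
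\end{proof}

\begin{prop}\label{real}
For $n\ge n_0$ and all $x$,
$$d_n(x)\asymp\frac{d_{n-1}(x)}{\bigl(1+q_{n+1}\dist(x,\Z/q_n)\bigr)^2}.$$
\end{prop}

\begin{proof}
If $q_{n+1}\le20q_n$, this follows from Lemma \ref{adjacent}. Suppose $q_{n+1}>20q_n$.

We have $|j\theta-jp_n/q_n|\le\ell_n$ for $|j|\le q_n$. So every point $g$ of the grid $\Z/q_n$ is, modulo $1$, within $\ell_n$ of some $j\theta$ with $1\le j\le q_n$. Lemmas \ref{adjacent} and \ref{tips} then give $d_n(g)\asymp d_{n-1}(g)$. For the same reason, every singular point of $F^{\circ q_n}$ has the form $h(y)$ with $y$ within $\ell_n$ of the grid.

Fill $[g+2\ell_n,\,g+1/q_n-2\ell_n]$, up to a remainder shorter than $\ell_n$, by consecutive intervals of length $\ell_n$. The map $F^{\circ q_n}-p_n$ shifts their images under $h$ by one place, and has negative Schwarzian derivative on them. The first and last images are comparable to the union. Now apply Lemma \ref{yoccoz}, and use Lemma \ref{adjacent} to pass to arbitrary $x$.
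\end{proof}

\sect{\S 6. A model for the Siegel disk.}
We now turn Proposition \ref{real} into information about the position of $\partial S$ in the plane. The decomposition into layers used below is inspired by Yoccoz's extension of circle conjugacies, presented in \cite{PZ}. The maps $T_n$ are holomorphic relatives of the changes of coordinates in Cheraghi's model \cite{Ch1}.

\begin{prop}\label{model}
Suppose $a_n=1$ for all large $n$. Then there is a quasiconformal homeomorphism $M:\C\to\C$, with dilatation bounded in terms of $q_{n_0}$ alone, such that:
\begin{enumerate}
\item[(i)] $M(0)=0$, and $M(z_*)=e^{2\pi}$ for some point with $|z_*|\asymp1$;
\item[(ii)] $\bigl\|\frac1{2\pi}\arg M(z(x))-x\bigr\|\le1/q_{n_0}$ for all $x$;
\item[(iii)] $|M(z(x))|\le e^{-b(x)}$ for all $x$.
\end{enumerate}
\end{prop}

\begin{proof}
For $n\ge n_0$, let $\Sigma_n$ be the strip $\{x+it:0\le t\le1/q_n\}$. All the maps between strips and half-planes below commute with translation by $1$.

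\smallskip
{\it Step 1: Layers outside $S$.}
Let $h_n$ be the piecewise linear map which agrees with $h$ on $\Z/q_n$. By Lemma \ref{adjacent}, $h_n'(x)\asymp q_nd_{n-1}(x)$. The homeomorphism $\sigma_n=h_n^{-1}\circ h_{n+1}$ satisfies $|\sigma_n(x)-x|\le2/q_n$. By Proposition \ref{real},
\begin{equation}\label{sigma}
\sigma_n'(x)\asymp\frac{a_{n+1}}{\bigl(1+q_{n+1}\dist(x,\Z/q_n)\bigr)^2}.
\end{equation}

Let $e_n$ be the piecewise linear function with $e_n(h(g))=d_{n-1}(g)$ for $g\in\Z/q_n$. By Lemma \ref{adjacent}, the $e_n$ are uniformly Lipschitz, $e_n(h(x))\asymp d_{n-1}(x)$, and $e_{n+p}\le e_n/2$ for a universal integer $p$. So the functions $y_n=e_n+\dots+e_{n+p-1}$ are uniformly Lipschitz, tend to $0$, and satisfy $y_n-y_{n+1}\asymp e_n$. Define
$$\Phi_n(x+it)=u-i\bigl[(1-q_nt)\,y_n(u)+q_nt\,y_{n+1}(u)\bigr],\qquad u=h_n(x).$$
This maps $\Sigma_n$ onto the layer of $\HH$ between the graphs of $-y_n$ and $-y_{n+1}$. We have $\partial_x\Phi_n=h_n'(x)(1+iO(1))$ and $\partial_t\Phi_n=iq_n(y_n-y_{n+1})(u)$, and both $h_n'(x)$ and $q_n(y_n-y_{n+1})(u)$ are comparable to $q_nd_{n-1}(x)$. Hence $\Phi_n$ is uniformly quasiconformal. Consecutive layers are glued by
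\begin{equation}\label{glue1}
\Phi_n(\sigma_n(x)+i/q_n)=\Phi_{n+1}(x).
\end{equation}

\smallskip
{\it Step 2: Model layers.}
Fix $n$, and abbreviate $q=q_n$, $a=a_{n+1}$ and $\rho=1-1/a$. On the closed upper half-plane put
$$T_n(\zeta)=\zeta+\frac i{2\pi q}\log\bigl(2a(1-\rho\xi)\bigr),\qquad\xi=e^{2\pi iq\zeta},$$
with the principal logarithm. This is a lift of the M\"obius map
$$\xi\mapsto\frac{(1-\rho)\xi}{2(1-\rho\xi)}=\frac{\rho+m_\rho(\xi)}{2(1+\rho)},\qquad\text{where } m_\rho(\xi)=\frac{\xi-\rho}{1-\rho\xi}.$$
So $T_n$ is univalent, and it maps the closed upper half-plane into the open one.

Let $\mu_n:\R\to\R$ be the lift of $m_\rho$ defined by $e^{2\pi iq\mu_n(x)}=m_\rho(e^{2\pi iqx})$ and $\mu_n(0)=0$. Then $|\mu_n(x)-x|\le1/q$. The derivative $\mu_n'=(1-\rho^2)/|1-\rho\xi|^2$ is comparable to the right side of (\ref{sigma}). Therefore $\mu_n\circ\sigma_n^{-1}$ is uniformly bi-Lipschitz and moves points by at most $3/q$. It follows that
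$$E_n(x+it)=(1-qt)x+qt\,\mu_n(\sigma_n^{-1}(x))+it$$
is a uniformly bi-Lipschitz homeomorphism of $\Sigma_n$.

Next define $\Theta_n$ on $\Sigma_n$, equal to the identity on $\R$, by
$$e^{2\pi iq\,\Theta_n(x+it)}=(1-qt)\,e^{2\pi iqx}+qt\,\frac{\rho+e^{2\pi iqx}}{2(1+\rho)} .$$
As $qt$ goes from $0$ to $1$, the right side describes strictly nested circles around $0$. Their center moves at speed at most $1/4$, while their radius decreases at speed at least $1/2$ and stays at least $1/4$. So the right side is a diffeomorphism in the variables $(qx \bmod 1,\,qt)$, with dilatation bounded independently of $\rho$. Thus $\Theta_n$ is a uniformly quasiconformal map from $\Sigma_n$ onto the region between $\R$ and $T_n(\R)$. By construction,
\begin{equation}\label{glue2}
\Theta_n\circ E_n(x)=x,\qquad\Theta_n\circ E_n(\sigma_n(x)+i/q_n)=T_n(x).
\end{equation}

\smallskip
{\it Step 3: Assembling the map.}
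On the layer $\Phi_n(\Sigma_n)$ put
$$\widetilde M=T_{n_0}\circ\dots\circ T_{n-1}\circ\Theta_n\circ E_n\circ\Phi_n^{-1}.$$
These definitions agree on common boundaries, by (\ref{glue1}) and (\ref{glue2}). Since the $T_j$ are conformal, the dilatation is bounded independently of $n$. Below the first layer put
$$\widetilde M\bigl(u-i(y_{n_0}(u)+t)\bigr)=h_{n_0}^{-1}(u)-it,\qquad t\ge0 .$$
By Lemma \ref{adjacent}, this is bi-Lipschitz with a constant depending only on $q_{n_0}$.

For all large $n$ we have $a_{n+1}=1$, so $T_n$ is the translation by $i\log2/(2\pi q_n)$. Hence the infinite compositions $\mathcal T_n=T_n\circ T_{n+1}\circ\cdots$ converge uniformly, and are univalent and analytic up to $\R$. For large $n$ and $w$ in the $n$-th layer, the point $\Theta_n\circ E_n\circ\Phi_n^{-1}(w)$ is within $O(1/q_n)$ of $h^{-1}(\re w)$. So $\widetilde M$ extends continuously to $\R$, with $\widetilde M(h(x))=\mathcal T_{n_0}(x)$.

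Define $M(\chi(w))=e^{2\pi i\widetilde M(w)}$ outside $S$. Inside $S$, send the point with linearizing coordinate $e^{2\pi i\zeta}$ to $e^{2\pi i\mathcal T_{n_0}(\zeta)}$, and put $M(0)=0$. The two definitions agree on $\partial S$ and give a homeomorphism of $\C$. It is quasiconformal with the stated bound, because the quasicircle $\partial S$ is removable.

The point $z_*=\chi(-i(y_{n_0}(0)+1))$ is sent to $e^{2\pi}$. Since $y_{n_0}\lesssim1$ and $\{0,c_0\}\subset\overline S\subset\{|z|\le2\}$, Koebe's theorem gives $|z_*|\asymp1$. This proves (i).

\smallskip
{\it Step 4: Estimates.}
Since $\re(1-\rho\xi)>0$, the map $T_n$ changes real parts by at most $1/(4q_n)$. Summing, we get
$$|\re\mathcal T_n(x)-x|\le1/q_n,$$
which proves (ii). Since $a|1-\rho\xi|\ge1$, every $T_n$ increases imaginary parts.

Suppose $n$ contributes to the sum (\ref{defb}), and let $\zeta=\mathcal T_{n+1}(x)$. Then $q_n|\re\zeta-x|\le q_n/q_{n+1}\le1/8$, so $\|q_n\re\zeta-\frac12\|<1/4$. Thus $\re\xi<0$ and $|1-\rho\xi|\ge1$. So $T_n$ raises $\zeta$ by at least $\log a_{n+1}/(2\pi q_n)$. Adding these contributions gives $2\pi\im\mathcal T_{n_0}(x)\ge b(x)$, which is (iii).
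\end{proof}

\sect{\S 7. Barriers.}
From now on $f=f_\theta$ is a Cremer polynomial. Let
$$\theta_N=[0;a_1,\dots,a_N,1,1,1,\dots],\qquad f_N=f_{\theta_N}.$$
For large $N$, the same $n_0$ serves for $\theta$ and $\theta_N$. The function (\ref{defb}) for $\theta_N$ is then the partial sum of $b$ over $n<N$. Objects attached to $f_N$ carry the index $N$ when this is needed for clarity. Constants may now depend on $\theta$, but not on $N$.

By Proposition \ref{model}(i), we may pass to a subsequence along which the maps $M_N$ converge locally uniformly to a homeomorphism of $\C$ fixing $0$. We may also assume that $\overline S_N$ converges to a continuum $H$ in the Hausdorff metric. Then $f(H)=H$, so $H\subset K(f)$. Since $K(f)$ is full and has no interior, $\C\setminus H$ is connected.

\begin{lem}\label{arcs}
The set where $b=\infty$ has Lebesgue measure at least $1/7$ in $\R/\Z$. If $b(x)=\infty$ and $\varepsilon>0$, then $x$ is interior to a closed interval $I$ such that $z_N(I)\subset\{|z|<\varepsilon\}$ for all large $N$.
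\end{lem}

\begin{proof}
Let $b_m$ be the partial sum of (\ref{defb}) over $n<m$. Let $\beta_m$ be the same sum with the condition on $x$ dropped, so that $\beta_m\to\infty$ by (\ref{div}). We have $0\le b_m\le\beta_m$, and $b_m$ has mean $\beta_m/4$. Hence $b_m\ge\beta_m/8$ on a set of measure at least $1/7$. The set of points where this holds for infinitely many $m$ also has measure at least $1/7$, and $b=\infty$ on it.

The conditions on $x$ in (\ref{defb}) are open. So if $b(x)=\infty$, then any prescribed number is exceeded by some $b_m$ on a neighborhood of $x$. Now apply Proposition \ref{model}(iii) and the equicontinuity of the maps $M_N^{-1}$ at $0$.
\end{proof}

\begin{lem}\label{beta}
We have $\beta\notin H$ and $\tau(H)\not\subset H$.
\end{lem}

\begin{proof}
Suppose $\beta\in H$. The repelling fixed point of $f_N$ lies outside $\overline S_N$ and tends to $\beta$. So $z_N(x_N)\to\beta$ for suitable $x_N$, and then also $z_N(x_N+\theta_N)\to\beta$. The images of these two sequences under $M_N$ have the same nonzero limit. But by Proposition \ref{model}(ii), their arguments differ by at least $2\pi(\|\theta_N\|-2/q_{n_0})$, which is bounded away from zero. This is a contradiction.

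If $\tau(H)\subset H$, then $f^{-1}(H)=H$. Since $\alpha\in H\cap J(f)$, this forces $H\supset J(f)\ni\beta$.
\end{proof}

The sides of our barriers are chains of bubbles, as in Petersen's puzzle \cite{Petersen}.

\begin{lem}\label{chains}
There is a constant $D$ with the following property. For all large $N$ and all $k\ge1$, there is a continuum $L_k\subset K(f_N)$ containing $B_k$ and the landing point of $R_{t_k}$, such that
$$(L_k\setminus B_k)\cup\{R_{t_k}(s):0<s\le2^{-k}\}$$
lies within distance $D$ of a point of $B_k$ in the hyperbolic metric of $U$. Here all objects refer to $f_N$.
\end{lem}

\begin{proof}
We use the notation of {\bf \S 5} for $f_N$.

Lifts of external rays under $\chi$ are asymptotic to vertical lines, and $G$ acts on these lines by an affine map of slope $1/2$. So $G$ preserves one lifted ray $\widetilde R$, which must cover the fixed ray $R_0$. The ray $R_0$ lands at the repelling fixed point. Hence $\widetilde R$ lands at a fixed point $\widetilde\beta\in\HH$ of $G$, and this point attracts all of $\HH$ under iteration of $G$.

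Since $0\in(v-1,v)$, the point $G(0)$ lies in $A\cap\HH$. So $G(A)$ is a compact subset of $\HH$ which meets $A$. Therefore
$$\widetilde L=A\cup G(A)\cup G^{\circ2}(A)\cup\dots\cup\{\widetilde\beta\}$$
is a continuum.

We next bound the position of $A$. By the Schwarz lemma for $G:\C_{(v,v+1)}\to\C_{(0,1)}$, the half-disk with diameter $[v,v+1]$ is mapped into the half-disk with diameter $[0,1]$. In particular $|P(v+\frac12-\frac i2)|\le2$. As a function of $e^{-\pi iw}$, the map $P$ sends the unit disk into a half-plane. It follows that
\begin{equation}\label{Pbound}
|P(w)|\lesssim1\qquad\text{for }\im w\le-1/2 .
\end{equation}
So $G$ maps the vertical half-line at $v+\frac12$ to a curve with bounded real part, which joins a point of $(0,1)$ to infinity. This curve and its translate by $-1$ avoid $A$ and enclose it. Thus the real part is bounded on $A$.

By Lemma \ref{beta}, the bubbles $B_0$ of the maps $f_N$ contain points converging to a point outside $H$. Since $\C\setminus H$ is connected, Harnack's inequality shows that the Green's function $2\pi|\im\chi^{-1}|$ of $U$ is bounded above and below at these points. So there is $w_1\in A$ with $|w_1|\asymp|\im w_1|\asymp1$.

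Let $\widetilde R'$ be the closure of the part of $\widetilde R$ of potential at most $4$, and let $w_2$ be its point of potential $4$. Rays landing at repelling points are stable \cite[Appendix B]{GM}. So the arcs $R_0([0,4])$ of $f_N$, with landing points included, converge uniformly to the corresponding arc of $f$. The limit arc avoids $H$, by Lemma \ref{beta}. Covering it by finitely many disks away from $H$, we see that $\widetilde R'$ has bounded hyperbolic diameter.

The Green's function of $U$ dominates the potential, so $1/2\le|\im w_2|\lesssim1$. Since $G(w_2)\in\widetilde R'$, the difference $w_2-G(w_2)=w_2/2-P(w_2)$ is bounded. By (\ref{Pbound}), $w_2$ is bounded. Hence $w_1$ and $w_2$ are a bounded hyperbolic distance apart. By the Schwarz lemma, the same bound holds for $G^{\circ j}(w_1)$ and $G^{\circ j}(w_2)\in\widetilde R'$. Thus $\widetilde R'$ and all the points $G^{\circ j}(w_1)$ lie within a bounded hyperbolic distance of $w_1$.

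Let $G_k:\overline\HH\to\overline\HH$ be the composition of $k$ translates of $G$ which agrees with $F^{-k}$ near $0$. Put $L_k=\chi(G_k(\widetilde L))$. This continuum consists of $B_k$, the bubbles $\chi(G_k(G^{\circ j}(A)))$ for $j\ge1$, and the landing point of the ray $\chi(G_k(\widetilde R))$. The union of this ray with $L_k\setminus\{c_{-k}\}$ is connected, and avoids the boundary of the sector in Theorem \ref{input}(a). So the angle of the ray lies in $W_k$, and therefore equals $t_k$.

The map $\chi\circ G_k:\HH\to U$ does not increase hyperbolic distances. So the required tail of $R_{t_k}$, and one point of each bubble in $L_k$, lie within a bounded distance of $\chi(G_k(w_1))\in B_k$. The bubbles with $j\ge1$ are disjoint from $\overline S$, so Theorem \ref{input}(c) bounds their diameters.
\end{proof}

It remains to join two such chains by a short path in the basin of infinity. This is done in the plane of $f$ itself.

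Let $n\ge n_0$. For $q_n\le k<q_{n+1}-q_n$, write $k'=k+q_n$, and let $J_k$ be the open arc of length $\ell_n$ between $-k\theta$ and $-k'\theta$. These arcs are disjoint, and contain no point $-j\theta$ with $0\le j<q_{n+1}$. Let $\widehat J_k$ be the open arc between $t_k$ and $t_{k'}$ which contains $\Pi^{-1}(J_k)$. It meets no gap $W_j$ with $j<k$, and $\Lambda$ has zero length. So $\widehat J_k$ has length at most $2^{-k}$.

Let $\eta_k$ be the path which follows the equipotential of level $2^{-k}$ along $\widehat J_k$ from $R_{t_k}$ to $R_{t_{k'}}$, and then descends $R_{t_{k'}}$ to the potential $2^{-k'}$. Call $k$ {\it good} if $\eta_k$ has Euclidean length at most $a_{n+1}^{-1/4}$. Let $Y_n$ be the union of the arcs $J_k$ with $k$ good.

\begin{lem}\label{tops}
The Lebesgue measure of $Y_n$ is $1-O(a_{n+1}^{-1/2})$.
\end{lem}

\begin{proof}
Consider the boxes
$$Q(t,i)=\{R_{t'}(s):|t'-t|\le2^{1-i},\ 2^{-i-2}\le s\le2^{1-i}\}.$$
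The path $\eta_k$ is a union of $q_n+1$ arcs, each well inside one of the boxes $Q(t_{k'},i)$ with $k\le i\le k'$. Apply the mean value inequality to the derivative of $\varphi^{-1}\circ\exp$. It bounds the length of each arc by a constant times the square root of the area of its box. By Cauchy--Schwarz,
$$\operatorname{length}(\eta_k)^2\lesssim q_n\sum_{i=k}^{k'}\operatorname{area}Q(t_{k'},i).$$

We claim that, as $k$ and $i$ vary, these boxes overlap with bounded multiplicity. A given point can lie in boxes for at most four values of $i$. Fix such an $i$, noting that $i\ge q_n$. The relevant indices $k'$ are among $q_n+1$ consecutive integers, and the angles $t_{k'}$ of the boxes containing the point lie in an arc of length $2^{2-i}$. This arc contains at most four of the gaps $W_j$ with $j<q_n$, since these have length at least $2^{-i}$. By {\bf \S 3}, its image under $\Pi$ has length at most $10\,\ell_{n-1}$. So the image contains a bounded number of the points $-k'\theta$, and the claim follows.

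All the boxes lie in a fixed bounded region. Hence $\sum_k\operatorname{length}(\eta_k)^2\lesssim q_n$, and at most $O(q_na_{n+1}^{1/2})$ indices are not good. The lemma follows, since $q_n\ell_n\le1/a_{n+1}$ and $q_{n+1}\ell_n\ge1-1/a_{n+1}$.
\end{proof}

\sect{\S 8. The main theorem.}
We can now strengthen the Cremer part of Theorem \ref{old} to an exact description.

\begin{thm}\label{main}
Let $f$ be a quadratic polynomial with a Cremer fixed point $\alpha$ of rotation number $\theta$. Then:
\begin{enumerate}
\item[$\bullet$] The angles $t\in\Lambda_\theta$ with $\Imp(t)=\{\alpha\}$ form a dense $G_\delta$ subset of $\Lambda_\theta$ of full $\nu$-measure. In particular, uncountably many external rays land at $\alpha$.
\item[$\bullet$] A point of $J(f)$ is biaccessible if and only if its orbit contains $\alpha$. Every such point is the landing point of uncountably many rays.
\end{enumerate}
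\end{thm}

Some angles of $\Lambda_\theta$ must be excluded in general, as the non-landing rays of \cite{Sorensen} show. The Siegel part of Theorem \ref{old} is not affected by our argument. There, the existence of biaccessible points depends on whether $c_0$ is accessible, which we do not address.

\begin{proof}
By (\ref{div}), there is a sequence of indices $n$ along which $a_{n+1}\to\infty$. Let $Y$ be the set of points which belong to $Y_n$ for infinitely many of these $n$. By Lemma \ref{tops}, $Y$ has full measure. Take $x\in Y$ with $b(x)=\infty$, and $t\in\Lambda$ with $\Pi(t)=x$. We will show that $\Imp(t)=\{0\}$.

Fix a small $\varepsilon>0$, and let $I$ be the interval given by Lemma \ref{arcs}. Choose $n$ in our sequence so large that $a_{n+1}^{-1/4}<\varepsilon$, that $I$ contains the $3\ell_n$-neighborhood of $x$, and that $x\in J_k$ for some good $k$. Then $t\in\widehat J_k$. We keep $n$ and $k$ fixed, and work in the plane of $f_N$. For all large $N$:
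\begin{enumerate}
\item[(1)] the numbers $q_n$, $q_{n+1}$, $t_k$ and $t_{k'}$ are the same as for $f$;
\item[(2)] the points $c_{q_n-k}$, $c_{-k}$ and $c_{-k'}$ lie on $z_N(I)\subset\{|z|<\varepsilon\}$;
\item[(3)] the path defined for $f_N$ by the same angles and potentials as $\eta_k$ has diameter less than $2\varepsilon$.
\end{enumerate}
By (2) and Theorem \ref{input}(c), the bubbles $B_k$ and $B_{k'}$ lie within $O(\varepsilon)$ of $0$.

The image of $\widehat\C\setminus\overline S_N$ under $z\mapsto1/z$ is a simply connected plane domain which omits $1/c_0$. By Koebe's theorem, $\log|1/z-1/c_0|$ is therefore uniformly Lipschitz for the hyperbolic metric of $U$. So a point within hyperbolic distance $D$ of a point of modulus $O(\varepsilon)$ has itself modulus $O(\varepsilon)$. By Lemma \ref{chains} and (3), the two sets
\begin{align*}
Q&=z_N(I)\cup L_k\cup L_{k'},\\
\Gamma&=R_{t_k}((0,2^{-k}])\cup\{R_{t'}(2^{-k}):t'\in\widehat J_k\}\cup R_{t_{k'}}((0,2^{-k}])
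\end{align*}
lie in a disk $|z|\le C\varepsilon$, with $C$ independent of $\varepsilon$, $n$, $k$ and $N$.

The set $Q$ is a continuum in $K(f_N)$, and both ends of $\Gamma$ land on it. So $\Gamma$ is a crosscut of the simply connected component of $\widehat\C\setminus Q$ containing $\infty$, and its two sides lie in different components of $\widehat\C\setminus(Q\cup\Gamma)$. One side belongs to the connected set
$$V=\{R_{t'}(s):t'\in\widehat J_k,\ 0<s<2^{-k}\}.$$
The other side belongs to the rest of the basin of infinity, which is also connected once $\Gamma$ is removed. Hence $V$ lies in a bounded component of $\C\setminus(Q\cup\Gamma)$, and so in the disk $|z|\le C\varepsilon$.

The set of pairs $(t',s)$ defining $V$ does not depend on $N$. Letting $N\to\infty$, we obtain for $f$ itself
$$|R_{t'}(s)|\le C\varepsilon\qquad\text{whenever } t'\in\widehat J_k\text{ and }0<s<2^{-k}.$$
Since $\widehat J_k$ is an open neighborhood of $t$, the impression of $t$ lies in the disk $|z|\le C\varepsilon$. As $\varepsilon$ is arbitrary, $\Imp(t)=\{0\}$.

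Let $\mathcal A=\{t\in\Lambda:\Imp(t)=\{0\}\}$. This is a $G_\delta$ set, by upper semicontinuity of impressions, and it is forward invariant under doubling. By Lemma \ref{arcs} and what we have just proved, $\nu(\mathcal A)\ge1/7$. Ergodicity gives $\nu(\mathcal A)=1$. Since $\nu$ has full support and no atoms, $\mathcal A$ is dense in $\Lambda$ and uncountable. This proves the first statement.

The critical orbit never reaches $\alpha$, since a postcritically finite polynomial has no Cremer point. So if $f^{\circ m}(z)=\alpha$, then $f^{\circ m}$ is a local homeomorphism at $z$, and each ray landing at $\alpha$ pulls back to a ray landing at $z$. The converse is Theorem \ref{old}.
\end{proof}

\begin{cor}
The set $J(f)\setminus\{\alpha\}$ has infinitely many connected components, and the biaccessible points form a countable dense subset of $J(f)$.
\end{cor}

\begin{proof}
Any $m$ rays landing at $\alpha$ cut the plane into $m$ sectors. Each sector contains a periodic ray, whose landing point is different from $\alpha$. The second claim holds because the iterated preimages of $\alpha$ are dense in $J(f)$.
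\end{proof}

The accessibility also passes to Cremer cycles of any period.

\begin{cor}
Every Cremer periodic point of a quadratic polynomial is the landing point of infinitely many external rays.
\end{cor}

\begin{proof}
Let $z$ be a Cremer point of period $p>1$ for the quadratic polynomial $g$. The parameter of $g$ lies on the boundary of a hyperbolic component of period $p$, and is not its root. By Douady--Hubbard renormalization \cite{DH}, $g^{\circ p}$ has a quadratic-like restriction around $z$ with connected filled Julia set $K'$. This restriction is hybrid equivalent to a Cremer polynomial $f_\theta$, with $z$ corresponding to $\alpha$. By Theorem \ref{main}, $z$ is accessible from $\C\setminus K'$.

Levin has shown that a point of a renormalized Julia set which is accessible from the complement of the small filled Julia set is the landing point of an external ray of the original polynomial \cite{Levin}. So a ray of $g$ lands at $z$. Its angle is irrational, because a rational ray lands at a point whose orbit falls on a repelling or parabolic cycle. Hence the images of this ray under the iterates of $g^{\circ p}$ are distinct, and they all land at $z$.
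\end{proof}

\end{document}
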